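\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dd}{\mathrm d}
\newcommand{\ds}{\,\mathrm ds}
\newcommand{\un}[1]{\mathbf 1_{#1}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\k}{\kappa}
\renewcommand{\a}{\alpha}

\begin{document}

\title[Post-gelation uniqueness and non-uniqueness]{Post-gelation uniqueness and non-uniqueness for coagulation equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Smoluchowski's coagulation equation is globally well-posed, through and after gelation, whenever the coagulation rate is a positive semidefinite kernel. The proof rests on the fact that the Hellinger distance between two solutions is non-increasing. It needs no growth condition and no explicit formula, and it applies to general cluster coagulation models. In particular, post-gelation solutions are unique for the rates $(mm')^\a$. We then show that positivity cannot simply be dropped. For each $\a\in(1/2,1]$, uniqueness fails for some rate bounded by $(mm')^\a$ with monodisperse initial concentrations, and for some smooth homogeneous rate comparable to $(mm')^\a$ with initial concentrations of finite mass.
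\end{abstract}

\maketitle

\section{Introduction}

\subsection{Coagulation models}
Consider particles with masses in $\N^*=\{1,2,\dots\}$, two of which merge at a symmetric rate $\k(m,m')\geq0$. Their concentrations are governed by Smoluchowski's equation
\begin{equation}\label{coagu}
\frac{\dd}{\dd t}c_t(m)=\frac12\sum_{m'=1}^{m-1}\k(m',m-m')c_t(m')c_t(m-m')-c_t(m)\sum_{m'\geq1}\k(m,m')c_t(m').
\end{equation}
In the cluster coagulation models of Norris \cite{NorrisCC}, the mass is replaced by a type in an arbitrary state space. An example is Bertoin's model with limited aggregations \cite{Bertoin}. There a particle has $a$ arms and mass $m$, and $(a,m)$ and $(a',m')$ merge into $(a+a'-2,m+m')$ at rate $aa'$.

\subsection{The gelation phase transition}
If $\k(m,m')\geq(mm')^\a$ with $\a>1/2$, the total mass $\sum_m mc_t(m)$ begins to decrease in finite time \cite{Jeon,EMP}. This is called gelation. The general uniqueness theorems \cite{BallCarr,Norris,FouLau} require a moment which blows up at gelation, so they say nothing about later times.

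Normand and Zambotti \cite{NZ} proved global well-posedness for $\k(m,m')=mm'$ and for the model with limited aggregations. In both cases a generating function solves a first order PDE. No such reduction is available for the rates $(mm')^\a$, $1/2<\a<1$, which are the standard model of gelation through surface interactions \cite{HEZ}.

\subsection{Main result}
We show that what makes the two models of \cite{NZ} well-posed is that their rates are \emph{positive semidefinite}: $\sum_{i,j}a_ia_j\k(x_i,x_j)\geq0$ for all finite families of types $x_i$ and real numbers $a_i$. For such a rate, any two solutions of \eqref{coagu} with finitely many particles satisfy
\begin{equation}\label{intro}
\sum_m\Big(\sqrt{c_t(m)}-\sqrt{c'_t(m)}\Big)^2\leq\sum_m\Big(\sqrt{c_0(m)}-\sqrt{c'_0(m)}\Big)^2,\qquad t\geq0.
\end{equation}
The estimate survives gelation because it only involves the balance of the \emph{number} of particles. Unlike mass, number has no flux to infinity.

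Theorem \ref{main} gives this contraction, and global existence and uniqueness, on a general state space. It contains the well-posedness statements of \cite[Theorems 2.2 and 4.2]{NZ}, with the same initial conditions and without the requirement made there on the second moment of the solution. It applies to $(mm')^\a$ for every $\a$, and more generally to all locally bounded product rates. For \eqref{coagu} with finite initial mass, well-posedness persists if one adds to the rate any perturbation of size $O(\sqrt{mm'})$.

One would like to have uniqueness for every rate bounded by $mm'$, or at least for every smooth homogeneous one. We prove that both statements are false. Let $\a\in(1/2,1]$.
\begin{itemize}
\item There is a rate $\k\leq(mm')^\a$ for which \eqref{coagu} has two solutions started from $c_0=\un{\{m=1\}}$ (Theorem \ref{mono}). They separate only once the second moment has blown up. In particular, the size $\sqrt{mm'}$ of the admissible perturbations has the optimal exponent.
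\item There is a smooth homogeneous rate, bounded above and below by multiples of $(mm')^\a$, for which \eqref{coagu} has two solutions with the same initial concentrations of finite mass (Theorem \ref{homog}).
\end{itemize}
These results do not classify all rates. In particular, they leave open the case of $m^\a m'^\beta+m^\beta m'^\a$ with $\a\neq\beta$ and $\a+\beta>1$.

\subsection{Bibliographical comments}
For the multiplicative rate, global uniqueness is due to Kokholm \cite{Kokholm} for monodisperse data and to \cite{NZ} in general; see also \cite{Rath}. Yeo \cite{Yeo} proved uniqueness for a related finite-dimensional flow, which describes frozen percolation with finitely many types. Diagonal rates give a triangular system \cite{BuffetPule}, for which uniqueness is immediate. Escobedo and Vel\'azquez \cite{EV} constructed regular solutions which lose mass for the rates $(mm')^\a$, locally in time and for data with a prescribed power tail. Merle and Normand \cite{MerleNormand} remark on the absence of post-gelation uniqueness results for other rates, and we know of no earlier one for $(mm')^\a$, $1/2<\a<1$, even with monodisperse data. Flory's equation, in which the gel keeps reacting, is a different problem that we do not consider; see \cite{NorrisCC,NZ,HP,AIM}.

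Kryven and Magnanini \cite{KM} use positive semidefinite spatial kernels to bound the gelation time, and work before that time. The role of positivity in our proof is reminiscent of the monotonicity condition of Lasry and Lions \cite{LL} for mean field games. The tail estimate in our existence proof is the one used for product rates in \cite{LT,Lau99,Lau00}.

Non-uniqueness was discovered by Norris \cite[Section 3]{Norris}. His example has infinitely many rationally independent initial masses, a rate defined through this algebraic structure, and two mass-conserving solutions which separate at once. Both of our examples build on his mechanism: each of infinitely many classes of particles absorbs the preceding one, and the outcome depends on the parity of the level at which the chain is cut. What has to be added is a way of producing the chain from monodisperse data, or of maintaining it under a homogeneous and everywhere positive rate.

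\subsection{Plan of the article}
Section 2 contains the main theorem and its proof. In Section 3 we apply it to the classical equation and to the model with limited aggregations. The two examples of non-uniqueness occupy Sections 4 and 5.

\section{Smoluchowski's equation}

Let $E$ be a standard Borel space and $\k:E\times E\to[0,\infty)$ a symmetric measurable function. Let $\Pi(x,y,\dd z)$ be a Markov kernel, symmetric in $(x,y)$, giving the type of the particle formed from $x$ and $y$. We use the following notation for $\sigma$-finite measures $\mu,\nu$ on $E$.
\begin{itemize}
\item $\la\mu,f\ra=\int f\,\dd\mu$, and $\|\cdot\|$ is the total variation norm.
\item $\k\mu(x)=\int\k(x,y)\,\mu(\dd y)$ and $\k(\mu,\nu)=\la\nu,\k\mu\ra$.
\item The gain and loss terms are
\[
Q^+(\mu)=\frac12\iint\k(x,y)\,\Pi(x,y,\cdot)\,\mu(\dd x)\mu(\dd y),\qquad Q^-(\mu)=(\k\mu)\,\mu .
\]
Their total masses are $\frac12\k(\mu,\mu)$ and $\k(\mu,\mu)$.
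\item $H(\mu,\nu)=\int(\sqrt u-\sqrt v)^2\,\dd\rho$ is the squared Hellinger distance, where $u,v$ are the densities of $\mu,\nu$ with respect to any dominating measure $\rho$.
\end{itemize}
Recall that $\sqrt H$ obeys the triangle inequality and that $H(\mu,\nu)\leq\|\mu-\nu\|$. By the Cauchy--Schwarz inequality, for $f\geq0$,
\begin{equation}\label{CS}
\la|\mu-\nu|,f\ra^2\leq2H(\mu,\nu)\,\la\mu+\nu,f^2\ra .
\end{equation}

\begin{definition}\label{defsol}
A measurable family $(\mu_t)_{t\geq0}$ of $\sigma$-finite measures is a solution of Smoluchowski's equation if, for all $t>0$, we have $\int_0^t\k(\mu_s,\mu_s)\ds<\infty$ and
\begin{equation}\label{smolu}
\mu_t+\int_0^tQ^-(\mu_s)\ds=\mu_0+\int_0^tQ^+(\mu_s)\ds .
\end{equation}
\end{definition}

The integrability condition says that the number of collisions is finite. For the two models of \cite{NZ} it is the condition imposed there. For \eqref{coagu} with finitely many particles it is automatic, see Lemma \ref{discrete}.

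Given a measurable $\varphi:E\to[0,\infty)$, we say that $\k$ satisfies $(P_\varphi)$ if
\[
\sum_{i,j}a_ia_j\,\k(x_i,x_j)\geq-\Big(\sum_i|a_i|\varphi(x_i)\Big)^2
\]
for all finite families $x_i\in E$, $a_i\in\R$. Thus $(P_0)$ means that $\k$ is positive semidefinite. If $\k$ differs from a positive semidefinite kernel by at most $\varphi(x)\varphi(y)$, then $(P_\varphi)$ holds.

\begin{theorem}\label{main}
Assume $(P_\varphi)$.
\begin{enumerate}
\item Let $(\mu_t)$, $(\mu_t')$ be solutions, set $H_t=H(\mu_t,\mu'_t)$, and suppose that $H_0<\infty$. If $\varphi=0$, then for all $t\geq0$
\begin{equation}\label{contr}
H_t+\frac14\int_0^t\k(\mu_s-\mu_s',\mu_s-\mu_s')\ds\leq H_0,
\end{equation}
and the integrand is non-negative. In particular, there is at most one solution for each $\sigma$-finite $\mu_0$. For general $\varphi$,
\begin{equation}\label{gron}
H_t\leq H_0\exp\Big(\frac12\int_0^t\la\mu_s+\mu_s',\varphi^2\ra\ds\Big)
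\end{equation}
whenever the integral is finite.
\item Suppose that there is a measurable $r:E\to(0,\infty)$ such that
\begin{itemize}
\item[(a)] if $\k(x,y)>0$, then $r(z)\leq r(x)+r(y)$ for $\Pi(x,y,\cdot)$-a.e.\ $z$;
\item[(b)] for each $R$ there is $C_R$ with $\k(x,y)\leq C_R\,r(x)r(y)$ whenever $r(x),r(y)\leq R$;
\item[(c)] either $\varphi=0$ and $\la\mu_0,r\wedge1\ra<\infty$, or $\varphi+\varphi^2\leq r$ and $\la\mu_0,r\ra<\infty$.
\end{itemize}
Then there is exactly one solution on $\R^+$ started from $\mu_0$.
\end{enumerate}
\end{theorem}

\begin{rem}
The constants $C_R$ are arbitrary, so (b) does not restrict the growth of $\k$. If $\varphi=0$ and the initial measures are finite, then $\mu_t(E)\leq\mu_0(E)$, and \eqref{CS} and \eqref{contr} give a stability estimate which is uniform in time:
\[
\sup_{t\geq0}\|\mu_t-\mu'_t\|^2\leq2\big(\mu_0(E)+\mu_0'(E)\big)\|\mu_0-\mu_0'\|.
\]
\end{rem}

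\subsection{Preliminaries}
We first extend $(P_\varphi)$ from finite sums to measures.

\begin{lemma}\label{pos}
Assume $(P_\varphi)$. For all $\sigma$-finite measures $\mu$ and $\nu$,
\[
2\k(\mu,\nu)\leq\k(\mu,\mu)+\k(\nu,\nu)+\la|\mu-\nu|,\varphi\ra^2 .
\]
\end{lemma}

\begin{proof}
Choose sets $F_n\uparrow E$ on which $\mu+\nu$ is finite and on which $\varphi$ and $x\mapsto\k(x,x)$ are bounded. By $(P_\varphi)$ for two points, $\k$ is bounded on $F_n\times F_n$. Let $\sigma=\un{F_n}(\mu-\nu)$. If $\sigma\neq0$, apply $(P_\varphi)$ to $k$ independent points $x_i$ of law $|\sigma|/\|\sigma\|$, with $a_i=\frac{\dd\sigma}{\dd|\sigma|}(x_i)$. Taking expectations, dividing by $k^2$ and letting $k\to\infty$ gives $\k(\sigma,\sigma)\geq-\la|\sigma|,\varphi\ra^2$. We expand the left side and let $n\to\infty$ by monotone convergence.
\end{proof}

The existence proof uses truncated equations, so we prove the basic estimate for them too. For a measurable $D\subset E$, a \emph{$D$-solution} is defined as in Definition \ref{defsol}, with $\un DQ^+$ in place of $Q^+$. In words, particles created outside $D$ are discarded.

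\subsection{Uniqueness of solutions}

\begin{prop}\label{key}
Assume $(P_\varphi)$. Let $(\mu_t)$ be a $D$-solution and $(\mu_t')$ a $D'$-solution, with $D\subset D'$. Suppose that $H_0<\infty$ and $\int_0^T\la\mu_s+\mu'_s,\varphi^2\ra\ds<\infty$. Then $\int_0^T\k(\mu_s,\mu'_s)\ds<\infty$ and, for $t\leq T$,
\begin{equation}\label{keyineq}
H_t+\frac14\int_0^t\k(\mu_s-\mu_s',\mu_s-\mu_s')\ds\leq H_0+e_t,
\end{equation}
where
\[
e_t=2\int_0^t\sqrt{Q^+(\mu_s)(D'\setminus D)\;Q^+(\mu'_s)(D'\setminus D)}\ds .
\]
Moreover,
\begin{equation}\label{keygron}
H_t\leq(H_0+e_t)\exp\Big(\frac12\int_0^t\la\mu_s+\mu_s',\varphi^2\ra\ds\Big).
\end{equation}
\end{prop}

\begin{proof}
(1) \emph{Integrability.} We have $\|\mu_t-\mu_0\|\leq\frac32\int_0^t\k(\mu_s,\mu_s)\ds$, and likewise for $\mu'$. Hence $H_t$ is bounded on $[0,T]$. By Lemma \ref{pos} and \eqref{CS},
\begin{equation}\label{cross}
2\k(\mu_s,\mu_s')\leq\k(\mu_s,\mu_s)+\k(\mu_s',\mu_s')+2H_s\la\mu_s+\mu_s',\varphi^2\ra .
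\end{equation}
Therefore $\k(\mu_s+\mu_s',\mu_s+\mu_s')$ is integrable on $[0,T]$, which will make all the integrals below finite.

(2) \emph{Densities.} Let $\rho_1$ be a finite measure dominating
\[
\mu_0+\mu_0'+\int_0^T\big(Q^+(\mu_s)+Q^+(\mu_s'))\ds,
\]
and set $\rho=\rho_1+\iint\Pi(x,y,\cdot)\rho_1(\dd x)\rho_1(\dd y)$. For $s\leq T$, the measures $\mu_s,\mu'_s$ are dominated by $\rho_1$, so $Q^+(\mu_s),Q^+(\mu_s')$ are dominated by $\rho$. Let $u_s,u_s',q_s,q_s'$ be jointly measurable $\rho$-densities of these four measures. Put
\[
\ell_s=\k\mu_s,\qquad\ell'_s=\k\mu'_s,\qquad p_s=\un Dq_s,\qquad p'_s=\un{D'}q_s'.
\]
By Fubini's theorem we may choose $u,u'$ so that, for $\rho$-a.e.\ $x$, they are non-negative and absolutely continuous in time, with
\[
\dot u=p-\ell u,\qquad\dot u'=p'-\ell'u'.
\]
We use the convention $\infty\cdot0=0$.

(3) \emph{A pointwise inequality.} Fix such an $x$ and let $g=\sqrt{uu'}$. Since $u'p+up'\geq2g\sqrt{pp'}$, for $\eta>0$ we have
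\[
\frac{\dd}{\dd s}\sqrt{g^2+\eta}=\frac{u'p+up'-(\ell+\ell')g^2}{2\sqrt{g^2+\eta}}\geq\frac{g}{\sqrt{g^2+\eta}}\sqrt{pp'}-\frac{\ell+\ell'}2\,g .
\]
At almost every time where $u=0$ we have $\dot u=0$, and so $p=0$. The same holds for $u'$. Thus $pp'=0$ almost everywhere on $\{g=0\}$. Integrating and letting $\eta\downarrow0$ gives
\[
g_t\geq g_0+\int_0^t\Big(\sqrt{pp'}-\frac{\ell+\ell'}2\,g\Big)\ds .
\]
So $h=(\sqrt u-\sqrt{u'})^2=u+u'-2g$ satisfies
\begin{equation}\label{pointwise}
h_t\leq h_0+\int_0^t\Big((\sqrt p-\sqrt{p'})^2-\ell u-\ell'u'+(\ell+\ell')g\Big)\ds .
\end{equation}
By inspection on $D$, on $D'\setminus D$ and off $D'$,
\begin{equation}\label{pq}
(\sqrt p-\sqrt{p'})^2\leq q+q'-2\sqrt{qq'}+2\sqrt{qq'}\,\un{D'\setminus D}.
\end{equation}

(4) \emph{The gain terms.} Fix $s$, drop it from the notation, and let $\theta=g\rho$ be the geometric mean of $\mu$ and $\mu'$. For every $\lambda>0$,
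\[
2g(x)g(y)\leq\lambda u(x)u(y)+\lambda^{-1}u'(x)u'(y),
\]
whence $2Q^+(\theta)\leq\lambda Q^+(\mu)+\lambda^{-1}Q^+(\mu')$. Taking the infimum over rational $\lambda$, we see that the density of $Q^+(\theta)$ is at most $\sqrt{qq'}$. Therefore
\[
\int\big(q+q'-2\sqrt{qq'}\big)\,\dd\rho\leq\frac12\k(\mu,\mu)+\frac12\k(\mu',\mu')-\k(\theta,\theta).
\]

(5) \emph{Conclusion.} We integrate \eqref{pointwise} against $\rho$. By the Cauchy--Schwarz inequality, the last term of \eqref{pq} contributes at most $e_t$. With $\bar\mu=(\mu+\mu')/2$, the other terms contribute at most the time integral of
\begin{multline*}
-\frac12\k(\mu,\mu)-\frac12\k(\mu',\mu')-\k(\theta,\theta)+2\k(\bar\mu,\theta)\\
=-\frac14\k(\mu-\mu',\mu-\mu')-\k(\bar\mu-\theta,\bar\mu-\theta).
\end{multline*}
Since $\bar\mu-\theta=\frac12h\rho$ is a non-negative measure and $\k\geq0$, we obtain \eqref{keyineq}. Finally, \eqref{cross} and Gronwall's lemma give \eqref{keygron}.
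\end{proof}

Taking $D=D'=E$ and using Lemma \ref{pos} proves point (1) of Theorem \ref{main}. Uniqueness in point (2) follows. Indeed, by (a), testing \eqref{smolu} with $r\wedge R$ and letting $R\to\infty$ gives $\la\mu_t,r\ra\leq\la\mu_0,r\ra$ for every solution. So by (c) the integral in \eqref{gron} is always finite.

\subsection{Existence of solutions}
Assume (a)--(c) and let $E_R=\{r\leq R\}$. For $R\geq1$, put
\[
f_R=(r/R)\wedge1,\qquad\omega(R)=\la\mu_0,f_R\ra .
\]
By dominated convergence, $\omega(R)\to0$ as $R\to\infty$.

Consider the Banach space of signed measures on $E_n$ with norm $\la|\nu|,r\ra$. By (a) and (b), the map $\nu\mapsto\un{E_n}Q^+(\nu)-Q^-(\nu)$ is a bounded quadratic map on it. Picard iteration therefore gives a local $E_n$-solution $\nu^n$ started from $\un{E_n}\mu_0$. It is non-negative: for a large constant $b$, the iteration for
\[
\dot\nu+b\nu=\un{E_n}Q^+(\nu)+(b-\k\nu)\nu
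\]
preserves positivity. By (a) the norm of $\nu^n_t$ does not increase, so $\nu^n$ is global.

\begin{lemma}\label{tails}
Let $\nu^{n,R}_s=\un{\{r>R\}}\nu^n_s$. For every $T>0$, we have
\[
\la\nu^n_T,f_R\ra\leq\omega(R),\qquad\int_0^TQ^+(\nu^n_s)(E\setminus E_n)\ds\leq\omega(n),
\]
\[
\Gamma_T:=\sup_n\int_0^T\k(\nu^n_s,\nu^n_s)\ds<\infty,\qquad\lim_{R\to\infty}\sup_n\int_0^T\k(\nu_s^n,\nu^{n,R}_s)\ds=0 .
\]
\end{lemma}

\begin{proof}
In a collision, $f_R(z)-f_R(x)-f_R(y)$ is non-positive, and it is at most $-1$ if $r(x),r(y)>R$. Testing the equation with $f_R$ thus gives
\[
\la\nu^n_T,f_R\ra+\int_0^T\la Q^+(\nu^n_s),f_R\un{E\setminus E_n}\ra\ds+\frac12\int_0^T\k(\nu^{n,R}_s,\nu^{n,R}_s)\ds\leq\omega(R).
\]
This proves the first bound, and the second one on taking $R=n$.

Set $\mathcal E(\nu)=\k(\nu,\nu)+2\la\nu,\varphi\ra^2$. Applying Lemma \ref{pos} to $\lambda\mu$ and $\nu/\lambda$ and optimizing in $\lambda$, we get
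\[
\k(\mu,\nu)\leq\sqrt{\mathcal E(\mu)\mathcal E(\nu)}
\]
when the right side is finite. By (c), there is a constant $C$ such that
\[
\la\nu^n_s,\varphi+\varphi^2\ra\leq C,\qquad\la\nu_s^{n,R},\varphi\ra\leq C/\sqrt R.
\]
Hence
\[
\int_0^T\mathcal E(\nu^{n,R}_s)\ds\leq2\omega(R)+2C^2T/R .
\]
On the other hand, $\mathcal E(\un{E_1}\nu^n_s)\leq C_1\omega(1)^2+2C^2$ by (b). Splitting $\nu^n_s=\un{E_1}\nu^n_s+\nu^{n,1}_s$, we find that $\int_0^T\mathcal E(\nu_s^n)\ds$ is bounded in $n$. The last two claims follow, using the Cauchy--Schwarz inequality in time.
\end{proof}

We apply Proposition \ref{key} to $\nu^n$ and $\nu^{n'}$ with $n<n'$. Here $H_0\leq\omega(n)$ and, by Lemma \ref{tails}, $e_T\leq\sqrt{2\omega(n)\Gamma_T}$. So \eqref{keygron} shows that
\[
\sup_{n'>n}\ \sup_{t\leq T}H(\nu^n_t,\nu^{n'}_t)\longrightarrow0\qquad\text{as }n\to\infty.
\]
By \eqref{CS} with $f=f_1$, the sequence $\nu^n_t$ converges in the norm $\la|\cdot|,f_1\ra$, locally uniformly in $t$, to a family $\mu_t$ started from $\mu_0$.

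By (b), the measures $\k(x,y)\nu^n_s(\dd x)\nu^n_s(\dd y)\ds$ converge in total variation on $E_R\times E_R\times[0,T]$ to $\k(x,y)\mu_s(\dd x)\mu_s(\dd y)\ds$. By Lemma \ref{tails}, their masses outside this set tend to $0$ as $R\to\infty$, uniformly in $n$. The limit measure is therefore finite, and the convergence holds on $E\times E\times[0,T]$. Thus $\int_0^tQ^\pm(\nu^n_s)\ds\to\int_0^tQ^\pm(\mu_s)\ds$ in total variation. The discarded part of the gain has mass at most $\omega(n)$, so $(\mu_t)$ satisfies \eqref{smolu}. The proof of Theorem \ref{main} is complete.

\section{The classical model and limited aggregations}

\subsection{The classical model}
Here $E=(0,\infty)$ or $\N^*$, and $\Pi(m,m',\cdot)=\delta_{m+m'}$. By a solution of \eqref{coagu} we mean a family of continuous non-negative functions $t\mapsto c_t(m)$ for which the series in \eqref{coagu} are locally integrable in time and the integrated equation holds.

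\begin{lemma}\label{discrete}
If $\sum_mc_0(m)<\infty$, every solution of \eqref{coagu} is a solution in the sense of Definition \ref{defsol}.
\end{lemma}

\begin{proof}
Summing \eqref{coagu} over $m\leq R$ gives
\[
\frac12\int_0^t\sum_{m,m'\leq R}\k(m,m')c_s(m)c_s(m')\ds\leq\sum_mc_0(m),
\]
and we let $R\to\infty$.
\end{proof}

\begin{cor}\label{classical}
Smoluchowski's equation has exactly one global solution in each of the following cases.
\begin{enumerate}
\item $\k$ is positive semidefinite and bounded on compact subsets of $(0,\infty)^2$, and $\mu_0$ is finite.
\item $\k(m,m')=(mm')^\a$ with $0<\a\leq1$, and $\la\mu_0,m^\a\wedge1\ra<\infty$.
\item $E=\N^*$, $\k=\k_0+\k_1$ with $\k_0$ positive semidefinite and $|\k_1|\leq C\sqrt{mm'}$, and $\la\mu_0,m\ra<\infty$.
\end{enumerate}
\end{cor}

\begin{proof}
Use Theorem \ref{main} with $r=1+m+1/m$ in the first case and $r=m^\a$ in the second. In the third, take $\varphi=\sqrt{Cm}$ and $r=(C+\sqrt C)m$, assuming as we may that $C>0$.
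\end{proof}

The case $\a=1$ of (2) is the well-posedness statement of \cite[Theorem 2.2]{NZ}. The case $\k_0=0$ of (3) is the classical result of \cite{BallCarr,Norris}. Positive semidefinite kernels are stable under sums and products. They include all rates $f(m)f(m')$, as well as
\[
(m\wedge m')^a(m\vee m')^b\quad(a\geq b),\qquad\frac{(mm')^a}{(m+m')^b}\quad(b\geq0).
\]
For the first family, write the rate as $(mm')^b\,(m^{a-b}\wedge m'^{a-b})$. For the second, write $(m+m')^{-b}$ as a Laplace transform.

\begin{rem}
Suppose that $\k(m,m')/m'\to0$ as $m'\to\infty$ for each $m$. Then the rescaled monodisperse Marcus--Lushnikov processes are tight, and their limit points solve \eqref{coagu} \cite{Jeon,FouGiet}. In case (3), and in particular for $(mm')^\a$ with $\a<1$, the whole sequence therefore converges at all times, including after gelation.
\end{rem}

\subsection{The model with limited aggregations}
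Take $E=\N\times\N^*$ and $r(a,m)=a+m$. The sets $\{r\leq R\}$ are finite, so (a) and (b) hold for any rate which vanishes when $aa'=0$. Theorem \ref{main} gives the following.

\begin{cor}
The model with limited aggregations has a unique global solution for every such positive semidefinite rate and every $c_0$ with $\la c_0,1\ra<\infty$. For the rate $aa'$, the numbers of arms $A_t=\la c_t,a\ra$ and $A_t'=\la c_t',a\ra$ of two solutions satisfy
\[
\int_0^\infty(A_t-A_t')^2\,\dd t\leq4H(c_0,c_0').
\]
\end{cor}

This contains the well-posedness statement of \cite[Theorem 4.2]{NZ}, and allows the reactivity of an arm to depend on the particle carrying it. In the same way, with $r=m$, the spatial model of \cite{KM} with rate $mm'G(x,x')$ is well-posed beyond gelation when $G$ is bounded and positive semidefinite.

\section{Non-uniqueness from monodisperse concentrations}

\begin{theorem}\label{mono}
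For every $\a\in(1/2,1]$, there is a rate $\k(m,m')\leq(mm')^\a$ on $\N^*$ for which \eqref{coagu} has two distinct solutions started from $c_0=\un{\{m=1\}}$.
\end{theorem}

Since $\k\leq mm'$, \cite[Theorem 2.1]{Norris} shows that the two solutions agree as long as the second moment of one of them remains bounded, in particular on $[0,1)$.

The powers of $2$ will form a closed gelling system. It leaks into a chain of classes made of multiples of $3$, each of which absorbs the preceding one.

Fix a large $n_0\geq4$. For $k\geq0$ and $n\geq n_0$, set
\[
\lambda_k=4^{\a k},\qquad a_n=2^{n^2},\qquad w_n=2^{n^3+n},
\]
\[
\mathcal C_n=\big\{m\in3\N:\ 3\cdot2^{n^3}\leq m\leq2^{(n+1)^3}\big\}.
\]
Up to symmetry, the only non-zero values of $\k$ are
\[
\k(2^k,2^k)=\lambda_k,\qquad\k(2^{n^3},2^{n^3+1})=2^{-n}\lambda_{n^3},
\]
\[
\k(m,m')=a_{n+1}w_{n+1}\qquad(m\in\mathcal C_n,\ m'\in\mathcal C_{n+1}).
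\]
As $a_{n+1}w_{n+1}=2^{n^3+O(n^2)}$ and $2\a>1$, we have $\k\leq(mm')^\a$ if $n_0$ is large enough.

\subsection{The powers of two}
No power of $2$ is a multiple of $3$. Hence the functions $e_k(t)=c_t(2^k)$ solve the closed system
\[
\dot e_k=\tfrac12\lambda_{k-1}e_{k-1}^2-\lambda_ke_k^2-\sum_{n\geq n_0}\un{\{k=n^3\text{ or }n^3+1\}}2^{-n}\lambda_{n^3}e_{n^3}e_{n^3+1},
\]
with $e_{-1}=0$. It is triangular by blocks, so it has a unique global solution, which is non-negative. Define
\[
\Phi_k(t)=2^k\lambda_k\int_0^te_k^2\ds,\qquad S_n(t)=2^{n^3}\lambda_{n^3}\int_0^te_{n^3}e_{n^3+1}\ds .
\]
The number of particles fed into $\mathcal C_n$ by time $t$ is $S_n(t)/w_n$. Put $\eta_j=\sum_{k>j}2^{-(\a-1/2)k}$.

\begin{lemma}\label{engine}
As $k\to\infty$, $\Phi_k(t)$ decreases to a limit $F(t)$, which is positive for large $t$. For all $n\geq n_0$,
\[
F/8\leq S_n\leq\min\big(1,\,2F+2\eta_{n^3}\big).
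\]
\end{lemma}

\begin{proof}
We have $\Phi_0(t)=t/(1+t)$. For $k\geq1$,
\begin{equation}\label{balance}
\Phi_{k-1}-\Phi_k=2^ke_k+\sum_n2^{-n}S_n\big(\un{\{k=n^3\}}+2\cdot\un{\{k=n^3+1\}}\big).
\end{equation}
So $\Phi_k$ is non-increasing in $k$ and at most $1$. By induction on $k$, $\lambda_ke_k^2\leq2^{-k}$, since the bound for $k-1$ gives $\dot e_k\leq2^{-k}-\lambda_ke_k^2$. In other words, $2^ke_k\leq2^{-(\a-1/2)k}$.

Let $k=n^3$ and $d=e_k-e_{k+1}$. The cross terms cancel in $\dot d$, and $\lambda_{k+1}\geq2\lambda_k$. Hence $\dot d\geq-\frac32\lambda_k(e_k+e_{k+1})d$, and $d\geq0$ because $d(0)=0$. It follows that
\[
F/8\leq\Phi_{k+1}/(2\cdot4^\a)\leq S_n\leq\Phi_k .
\]
We now sum \eqref{balance} over $k>j$. Only indices $n$ with $n^3\geq j$ contribute, and for these $S_n\leq\Phi_j$. Since $3\sum_{n\geq4}2^{-n}<1/2$, we get
\[
\Phi_j\leq2F+2\sum_{k>j}2^ke_k\leq2F+2\eta_j .
\]
This gives the upper bound on $S_n$. Finally, each $e_k$ is Lipschitz and square integrable, so it tends to $0$ as $t\to\infty$. The case $j=0$ and dominated convergence give $\liminf_{t\to\infty}F(t)\geq1/2$.
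\end{proof}

\subsection{The chain}
For $N\geq n_0$, let $c^N$ be the solution obtained when $\k$ is replaced by $0$ on $\mathcal C_n\times\mathcal C_{n+1}$ for all $n\geq N$. The $e_k$ are unchanged. Given them, only finitely many masses react, so $c^N$ exists globally and has total mass at most $1$.

Let $P_n=w_n\sum_{m\in\mathcal C_n}c^N(m)$. When a particle of $\mathcal C_n$ absorbs one of $\mathcal C_{n-1}$, the product either stays in $\mathcal C_n$ or has a mass in $(2^{(n+1)^3},2\cdot2^{(n+1)^3}]$. In the second case it never reacts again. Let $O_n(t)/w_n$ be the number of particles lost in this way by time $t$. Since the total mass is at most $1$, we have $O_n\leq w_n2^{-(n+1)^3}\leq2^{-3n^2}$. Moreover,
\begin{equation}\label{chain}
\dot P_n=\dot S_n-\un{\{n<N\}}\,a_{n+1}P_{n+1}P_n-\dot O_n,\qquad P_n(0)=0 .
\end{equation}
Fix $T$ such that $\int_0^TF\,\dd t>0$.

\begin{lemma}\label{parity}
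There is $n_1>n_0$, independent of $N$, such that if $n_1\leq n\leq N$ and $N-n$ is even, then
\[
P_n\geq F/24-2^{-3n^2}\ \text{ on }[0,T],\qquad a_{n-1}\int_0^TP_{n-1}\,\dd t\leq1 .
\]
\end{lemma}

\begin{proof}
We argue by downward induction on $n$. The loss rate $\un{\{n<N\}}a_{n+1}P_{n+1}$ in \eqref{chain} has integral at most $1$ on $[0,T]$: it vanishes if $n=N$, and otherwise this is the second claim for $n+2$. Variation of constants gives $P_n\geq S_n/e-O_n$, and the first claim follows from Lemma \ref{engine}.

Write $S=S_{n-1}$, $P=P_{n-1}$ and $\vartheta=1/a_n$. For $n_1$ large, $2\eta_{(n-1)^3}+48\cdot2^{-3n^2}\leq\vartheta$. The first claim and Lemma \ref{engine} then give $P_n\geq(S-\vartheta)/48$. In particular, $P_n\geq(S+\vartheta)/144$ when $S>2\vartheta$. By \eqref{chain},
\[
\frac{\dd}{\dd t}\,\frac P{S+\vartheta}\leq\frac{\dot S}{S+\vartheta}-\frac{a_n}{144}\,P\,\un{\{S>2\vartheta\}} .
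\]
We integrate this, using $S\leq1$, and note that $P\leq S\leq2\vartheta$ at the remaining times. This gives
\[
a_{n-1}\int_0^TP\,\dd t\leq2^{1-2n}\big(2T+144\log(1+2^{n^2})\big),
\]
which is at most $1$ if $n_1$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mono}]
Each mass reacts with finitely many others, and $c^N\leq1$. So for each $m$ the functions $t\mapsto c^N_t(m)$ are equi-Lipschitz, and every subsequential limit solves \eqref{coagu}. Take one limit along even $N$ and one along odd $N$, and fix $n\geq n_1$. By Lemma \ref{parity}, $\int_0^TP_n\,\dd t$ is at least $\frac1{24}\int_0^TF\,\dd t-T2^{-3n^2}$ for one limit, and at most $2^{-n^2}$ for the other. For large $n$, this shows that the two limits differ.
\end{proof}

\section{Non-uniqueness for a homogeneous rate}

\begin{theorem}\label{homog}
For every $\a\in(1/2,1]$, there are a rate $\k\in C^\infty((0,\infty)^2)$, homogeneous of degree $2\a$, and constants $0<\eps<C$ with
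\[
\eps(mm')^\a\leq\k(m,m')\leq C(mm')^\a,
\]
such that \eqref{coagu} has two distinct solutions for some initial concentrations of finite mass.
\end{theorem}

Let $\gamma=2\a-1\in(0,1]$, and fix
\[
L=1000,\qquad w=6L^2,\qquad\delta=1/(100L^2),\qquad A=4\log(1/\delta).
\]
We choose a large integer $B\geq Lw^3$, and then a small $\eps\in(0,1)$ depending on $B$. Neither will depend on the indices $n$ and $N$ below. Put $u=B/w$ and $q=B^\gamma/2$, which are large with $B$. Take a smooth $\chi:(0,\infty)\to[0,1]$ equal to $1$ on $[2u,BL]$ and vanishing outside $[u,2BL]$. Define the symmetric rate
\[
\k(m,m')=\eps(mm')^\a+m\,m'^\gamma\chi(m/m'),\qquad m\geq m'.
\]
Since $mm'^\gamma=(mm')^\a(m/m')^{1-\a}$, it has the stated properties. Also $\k\leq2mm'^\gamma$ for $m\geq m'$. Let
\[
X_n=B^n,\qquad p_n=(2B)^{-n},\qquad c_0=\sum_{n\geq0}p_n\delta_{X_n}.
\]
The initial mass is $2$, and $X_n^{2\a}p_n=X_n^\gamma2^{-n}=q^n$. We also set
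\[
I_n=[X_n,LX_n],\qquad Y_n=X_{n+1}/w^3\geq LX_n,\qquad T_n=Aq^{1-n}.
\]
We shall see that the particles of $I_n$ absorb those near $X_{n-1}$ within time $T_n$, unless they are themselves absorbed first.

Let $c=c^N$ be the solution started from $\sum_{n\leq N}p_n\delta_{X_n}$, with the rate $\k^N=\k\un{\{m,m'\leq X_{N+2}\}}$. This is a finite, mass-conserving system. For any $f$,
\[
\frac{\dd}{\dd t}\la c_t,f\ra=\frac12\sum_{m,m'}\k^N(m,m')\,\Delta f(m,m')\,c_t(m)c_t(m'),
\]
where $\Delta f(m,m')=f(m+m')-f(m)-f(m')$. A \emph{crossing} of $Y$ is a collision with $m,m'\leq Y<m+m'$. The number of crossings up to time $t$ is
\[
i(Y,t)=\frac12\int_0^t\sum_{m,m'\leq Y<m+m'}\k^N(m,m')c_s(m)c_s(m')\ds,
\]
and we write $i_n(t)=i(Y_n,t)$.

\subsection{Preliminaries}
The next lemma says that up to time $T_n$ little comes from the lower scales.

\begin{lemma}\label{local}
For $n\geq2$ and $t\leq T_n$,
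\[
\sum_{m\geq X_n}m\,c_t(m)\leq24\cdot2^{-n},\qquad i_n(t)\leq\delta p_{n+1}.
\]
\end{lemma}

\begin{proof}
(1) Let $y=X_{n-2}$ and $f(m)=m(m\wedge y)^\gamma$. Take $m\geq m'$. If $m'>y$, then $\Delta f=0$. Otherwise $\Delta f\leq f(m+m')-f(m)\leq4m'(m\wedge y)^\gamma$. In both cases $\k\Delta f\leq8f(m)f(m')$, so
\[
\frac{\dd}{\dd t}\la c_t,f\ra\leq4\la c_t,f\ra^2 .
\]
Initially $\la c_0^N,f\ra\leq3q^{n-2}$. For $q\geq24A$ we get $\la c_t,f\ra\leq6q^{n-2}$ on $[0,T_n]$. Dividing by $y^\gamma=(2q)^{n-2}$ proves the first bound.

(2) Let
\[
G_Y(t)=\sum_{m\leq Y}m^{2\a}c_t(m)+Y^{2\a}\,i(Y,t).
\]
Collisions involving a particle larger than $Y$ do not increase $G_Y$. For the others, with $m\geq m'$, we use
\[
(m+m')^{2\a}-m^{2\a}-m'^{2\a}\leq\min\big(2(mm')^\a,\ 4m^\gamma m'\big).
\]
We apply the first bound to the $\eps$-part of $\k$. We apply the second to the $\chi$-part, in which $m'\leq Y/u$. This gives
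\[
\dot G_Y\leq\eps G_Y^2+4G_YG_{Y/u},\qquad\text{and also}\qquad\dot G_Y\leq5G_Y^2 .
\]
Write $G^{(j)}=G_{Y_n/u^j}$ for $j=0,1,2$. Since $Y_n/u^j<X_{n+1-j}$, we have $G^{(j)}(0)\leq2q^{n-j}$.

The second inequality gives $G^{(2)}\leq4q^{n-2}$ on $[0,T_n]$. The first inequality and a continuity argument then give $G^{(1)}\leq4q^{n-1}$, provided $4\eps A+16A/q<\log2$. In the same way, $G^{(0)}\leq4e^{16A}q^n$, provided $4\eps Aqe^{16A}<\log2$. Therefore
\[
i_n(T_n)\leq4e^{16A}q^nY_n^{-2\a}\leq4e^{16A}w^6q^{-1}p_{n+1},
\]
which is at most $\delta p_{n+1}$ for $B$ large.
\end{proof}

\subsection{The chain}
Let $V_n(t)=c_t\big((Y_n,3L^2X_{n+1}]\big)$.

\begin{lemma}\label{parity2}
If $2\leq n\leq N$ and $N-n$ is even, then
\begin{equation}\label{Vn}
V_n(T_{n+2})\leq2\delta p_{n+1},
\end{equation}
\begin{equation}\label{In}
c_t(I_n)\geq p_n/2,\qquad t\leq T_n .
\end{equation}
\end{lemma}

\begin{proof}
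We again use downward induction. Only crossings of $Y_n$ can increase $V_n$. Since $V_N(0)=0$, Lemma \ref{local} gives \eqref{Vn} for $n=N$.

(1) \emph{\eqref{In} for $n+2$ implies \eqref{Vn} for $n$.} If $m\in I_{n+2}$ and $m'\in[X_{n+1},3L^2X_{n+1}]$, then $m/m'\in[2u,BL]$. So up to time $T_{n+2}$, each such $m'$ is absorbed at rate at least
\[
X_{n+2}X_{n+1}^\gamma\,p_{n+2}/2=q^{n+1}/4 .
\]
The interval $(Y_n,X_{n+1})$ is initially empty, so it contains at most $i_n(t)$ particles at time $t$. Hence
\[
\frac{\dd}{\dd t}(V_n-i_n)\leq-\frac{q^{n+1}}4(V_n-i_n).
\]
As $V_n(0)=p_{n+1}$, we get $V_n(T_{n+2})\leq i_n(T_{n+2})+e^{-A/4}p_{n+1}\leq2\delta p_{n+1}$.

(2) \emph{\eqref{Vn} implies \eqref{In}.} The number of particles in $I_n$ can only decrease through a crossing of $LX_n$, or through a collision between $m\in I_n$ and $m'\geq X_n$. We split these losses, up to time $T_n$, into four parts and show that each is at most $p_n/20$. By Lemma \ref{local}, $c_t(I_n)\leq24p_n$.

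\emph{Crossings.} Each crossing of $LX_n$ adds at least $LX_n$ to the mass carried by particles larger than $LX_n$, and no collision decreases this mass. By Lemma \ref{local}, the number of crossings is at most $24p_n/L$. They remove at most $48p_n/L\leq p_n/20$ particles.

\emph{The $\eps$-part.} We have $\sum_{m'\geq X_n}m'^\a c_t(m')\leq24X_n^{\a-1}2^{-n}$. So the $\eps$-part of $\k$ removes at most $576\,\eps Lq^np_nT_n=576\,\eps LAq\,p_n$ particles. This is at most $p_n/20$ for $\eps$ small.

\emph{The $\chi$-part before $T_{n+2}$.} Since $u>L$, the $\chi$-part of $\k(m,m')$ vanishes unless $um\leq m'\leq2BLm$, in which case $m'\in(Y_n,2L^2X_{n+1}]$. Let $J(t)$ be the number of particles of $I_n$ that it has removed by time $t$. Then
\[
\dot J\leq(LX_n)^\gamma\cdot24p_n\cdot24\cdot2^{-n}\leq576Lq^np_n .
\]
So $J(T_{n+2})\leq576LAp_n/q\leq p_n/20$ for $B$ large.

\emph{The $\chi$-part after $T_{n+2}$.} We use the fact that a particle can only absorb a bounded number of particles of $I_n$ before becoming too large. Let
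\[
g(m)=(3L^2X_{n+1}-m)_+\,\un{\{m>Y_n\}}.
\]
For a crossing of $Y_n$ we have $\Delta g\leq3L^2X_{n+1}$, and for all other collisions $\Delta g\leq0$. For the collisions counted by $J$, $\Delta g=-m\leq-X_n$. Testing the equation with $g$ on $[T_{n+2},T_n]$ gives
\[
X_n\big(J(T_n)-J(T_{n+2})\big)\leq3L^2X_{n+1}\big(V_n(T_{n+2})+i_n(T_n)\big).
\]
Hence $J(T_n)-J(T_{n+2})\leq9L^2B\delta p_{n+1}=\frac92L^2\delta p_n\leq p_n/20$.

Since $c_0^N(I_n)=p_n$, this proves \eqref{In}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{homog}]
On $\N^*$ we have $\k\leq2mm'$, and the mass is at most $2$. So the functions $t\mapsto c^N_t(m)$ are equi-Lipschitz for each $m$, and we may extract limits along even and along odd $N$.

Testing the equation with $(m/R)\wedge1$, as in Lemma \ref{tails}, gives
\[
\frac\eps2\int_0^\infty\Big(\sum_{R<m'\leq X_{N+2}}m'^\a c^N_t(m')\Big)^2\dd t\leq\frac2R .
\]
Moreover, $\k(m,m')=\eps(mm')^\a$ for $m'>2BLm$. The tails of the series in \eqref{coagu} are therefore small in $L^2(\dd t)$, uniformly in $N$. So both limits solve \eqref{coagu} with initial value $c_0$.

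For even $N$, \eqref{Vn} with $n=2$ gives $c^N_{T_4}(I_3)\leq2\delta p_3$. For odd $N$, \eqref{In} with $n=3$ gives $c^N_{T_4}(I_3)\geq p_3/2$. Since $I_3$ contains finitely many integers, both bounds pass to the limit, and the two solutions are distinct.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AIM}
L.~Andreis, T.~Iyer and E.~Magnanini.
Convergence of cluster coagulation dynamics.
arXiv:2406.12401.

\bibitem{BallCarr}
J.~M. Ball and J.~Carr.
The discrete coagulation-fragmentation equations: existence, uniqueness, and density conservation.
{\em J. Stat. Phys.}, 61:203--234, 1990.

\bibitem{Bertoin}
J.~Bertoin.
Two solvable systems of coagulation equations with limited aggregations.
{\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 26:2073--2089, 2009.

\bibitem{BuffetPule}
E.~Buffet and J.~V. Pul\'e.
Gelation: the diagonal case revisited.
{\em Nonlinearity}, 2:373--381, 1989.

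\bibitem{EMP}
M.~Escobedo, S.~Mischler and B.~Perthame.
Gelation in coagulation and fragmentation models.
{\em Comm. Math. Phys.}, 231:157--188, 2002.

\bibitem{EV}
M.~Escobedo and J.~J.~L. Vel\'azquez.
Classical non-mass-preserving solutions of coagulation equations.
{\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 29:589--635, 2012.

\bibitem{FouGiet}
N.~Fournier and J.-S. Giet.
Convergence of the Marcus--Lushnikov process.
{\em Methodol. Comput. Appl. Probab.}, 6:219--231, 2004.

\bibitem{FouLau}
N.~Fournier and P.~Lauren\c cot.
Well-posedness of Smoluchowski's coagulation equation for a class of homogeneous kernels.
{\em J. Funct. Anal.}, 233:351--379, 2006.

\bibitem{HEZ}
E.~M. Hendriks, M.~H. Ernst and R.~M. Ziff.
Coagulation equations with gelation.
{\em J. Stat. Phys.}, 31:519--563, 1983.

\bibitem{HP}
D.~Heydecker and R.~I.~A. Patterson.
Bilinear coagulation equations.
arXiv:1902.07686.

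\bibitem{Jeon}
I.~Jeon.
Existence of gelling solutions for coagulation-fragmentation equations.
{\em Comm. Math. Phys.}, 194:541--567, 1998.

\bibitem{Kokholm}
N.~J. Kokholm.
On Smoluchowski's coagulation equation.
{\em J. Phys. A}, 21:839--842, 1988.

\bibitem{KM}
I.~Kryven and E.~Magnanini.
Spatial coagulation systems with Mercer kernels: replicator dynamics and gelation.
arXiv:2606.22967.

\bibitem{LL}
J.-M. Lasry and P.-L. Lions.
Mean field games.
{\em Jpn. J. Math.}, 2:229--260, 2007.

\bibitem{Lau99}
P.~Lauren\c cot.
Global solutions to the discrete coagulation equations.
{\em Mathematika}, 46:433--442, 1999.

\bibitem{Lau00}
P.~Lauren\c cot.
On a class of continuous coagulation-fragmentation equations.
{\em J. Differential Equations}, 167:245--274, 2000.

\bibitem{LT}
F.~Leyvraz and H.~R. Tschudi.
Singularities in the kinetics of coagulation processes.
{\em J. Phys. A}, 14:3389--3405, 1981.

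\bibitem{MerleNormand}
M.~Merle and R.~Normand.
Self-organized criticality in a discrete model for Smoluchowski's equation.
arXiv:1410.8338.

\bibitem{NZ}
R.~Normand and L.~Zambotti.
Uniqueness of post-gelation solutions of a class of coagulation equations.
{\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 28:189--215, 2011. arXiv:1002.0702.

\bibitem{Norris}
J.~R. Norris.
Smoluchowski's coagulation equation: uniqueness, nonuniqueness and a hydrodynamic limit for the stochastic coalescent.
{\em Ann. Appl. Probab.}, 9:78--109, 1999.

\bibitem{NorrisCC}
J.~R. Norris.
Cluster coagulation.
{\em Comm. Math. Phys.}, 209:407--435, 2000.

\bibitem{Rath}
B.~R\'ath.
Mean field frozen percolation.
{\em J. Stat. Phys.}, 137:459--499, 2009.

\bibitem{Yeo}
D.~Yeo.
Frozen percolation on inhomogeneous random graphs.
arXiv:1810.02750.

\end{thebibliography}
\end{document}
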